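\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[english]{babel}
\usepackage[margin=22mm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
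\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{Bulk domination and anomalous spreading for the\\ discrete Gaussian free field with free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the discrete Gaussian free field with free boundary conditions on lattice approximations of a planar Lipschitz domain. Its variance doubles at the boundary, which to first order makes the boundary exactly as high as the bulk. Suppose that the boundary consists of finitely many graphs with Lipschitz constant $L<1$, as it does for polygons, smooth domains and convex domains. We prove that the centred maximum converges in law to a randomly shifted Gumbel variable, and that the extremal process converges to a decorated Poisson point process driven by the critical Liouville measure of the free boundary field. The threshold $1$ is sharp. For $L>1$ even the leading order of the maximum can be larger, and we compute its largest possible value. The same transition follows for the cover time of the reflected random walk. The proofs compare the field with a reducible two-type branching random walk, which we analyse by the method that Belloum and Mallein \cite{BM} used for branching Brownian motion.
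\end{abstract}

\section{Introduction}
\label{sec:intro}

The \emph{discrete Gaussian free field} (or DGFF) on a finite connected subgraph $(V,E)$ of $\Z^2$ is the random function $h:V\to\R$ with density proportional to $e^{-\cE(h)/4\pi}$, where
\[
  \cE(u)=\sum_{\{x,y\}\in E}(u(x)-u(y))^2 .
\]
This density is invariant under the addition of constants, so one more condition is needed. The usual choice is to prescribe the value $0$ on the boundary. In a domain of diameter of order $N$, the leading order of the maximum of this \emph{Dirichlet} field was found by Bolthausen, Deuschel and Giacomin \cite{BDG}. Bramson and Zeitouni \cite{BZ} proved that the maximum is tight around
\begin{equation}
  \label{eqn:mN}
  m_N:=2\log N-\tfrac34\log\log N,
\end{equation}
and Bramson, Ding and Zeitouni \cite{BDZ} obtained its convergence in law. Biskup and Louidor \cite{BL16,BL18,BL20} then described the whole extremal process and identified its intensity with the critical Liouville measure.

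This article deals with the field with \emph{free boundary}. No value is prescribed, and the constant is fixed by the condition $\sum_{x\in V}h_x=0$. Its increments are given by the effective resistances of $(V,E)$, so it is the field attached to the random walk reflected at the boundary. At distance $d$ from a flat piece of boundary its variance is about $\log N+\log(N/d)$. The $N$ boundary vertices therefore reach the height $2\log N$, just as the $N^2$ bulk vertices do. The general convergence criterion of Ding, Roy and Zeitouni \cite{DRZ} requires variances at most $\log N+O(1)$ and does not apply. To our knowledge, neither the convergence nor the tightness of the maximum around $m_N$ was known, even in a square.

The answer depends on the roughness of the boundary. Let $D\subset\R^2$ be a bounded connected Lipschitz domain. We say that $D$ \emph{has slope $L>0$} if $\partial D$ is a finite union of arcs, disjoint except for their endpoints, each of which is the graph of an $L$-Lipschitz function in suitable orthonormal coordinates. Nothing more is asked of the angles at the endpoints. Every Lipschitz domain has slope $L$ for some $L$. Polygons, piecewise $C^1$ Lipschitz domains and convex domains have slope $L$ for every $L>0$.

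Write $d_N(x)=\dist(x,\R^2\setminus ND)$. A sequence $G_N=(V_N,E_N)$ of connected subgraphs of $\Z^2$ is an \emph{admissible approximation} of $D$ if, for $N$ large enough:
\begin{itemize}
  \item[(A1)] $V_N\subset N\overline D$;
  \item[(A2)] for some constant $\kappa\geq2$, every edge of $\Z^2$ with an endpoint in $\{d_N\geq\kappa\}$ belongs to $E_N$;
  \item[(A3)] for every $k$, the graph distance from a vertex of $V_N$ to $\{d_N\geq k\}$ is bounded, uniformly in the vertex and in $N$.
\end{itemize}
These conditions rule out long dead ends created by the discretisation. They hold for the usual box. For any $D$, they hold for the union of the lattice paths in $ND$ that start in $\{d_N\geq2\}$ and have length at most a large constant. From now on, $h$ is the free boundary DGFF on such a graph $G_N$, and
\[
  M_N=\max_{x\in V_N}h_x,\qquad \eta_N=\sum_{x\in V_N}\delta_{(x/N,\;h_x-m_N)}.
\]

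Let $\Gamma$ be the continuum free boundary field, that is, the centred Gaussian generalised function on $D$ with
\[
  \Var\br{\Gamma,f}=2\pi\sup\Big\{\Big(\int_Dfv\Big)^2: v\in H^1(D),\ \int_Dv=0,\ \int_D|\nabla v|^2\leq1\Big\}.
\]
Let $\Gamma_\epsilon$ be its convolution with a fixed smooth radial mollifier at scale $\epsilon$. Its \emph{critical Liouville measure} is the limit in probability, for the vague topology on $D$,
\begin{equation}
  \label{eqn:defZ}
  Z(\dd z)=\lim_{\epsilon\to0}\sqrt{\log(1/\epsilon)}\;\epsilon^2e^{2\Gamma_\epsilon(z)}\,\dd z,
\end{equation}
see \cite{DRSV,JS,Pow}. Given a random measure $I$ on $D\times\R$ and a law $\mathfrak D$ on point measures, $\mathrm{DPPP}(I,\mathfrak D)$ denotes the decorated Poisson point process $\sum_i\sum_{d\in\mathcal D_i}\delta_{(z_i,t_i+d)}$. Here $(z_i,t_i)$ is, given $I$, a Poisson process with intensity $I$, and the $\mathcal D_i$ are independent with law $\mathfrak D$. We write $\mathcal T$ for the set of bounded continuous functions $\phi\geq0$ on $\overline D\times\R$ that vanish on $\overline D\times(-\infty,-A]$ for some $A$.

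Our first result covers the domains in which the bulk wins.

\begin{theorem}[Domination of the bulk]
\label{thm:bulk}
Assume that $D$ has slope $L<1$. Then $0<Z(D)<\infty$ a.s., and for all $\phi\in\mathcal T$,
\[
  \lim_{N\to\infty}\br{\eta_N,\phi}=\br{\eta,\phi}\quad\text{in law},
\]
where $\eta$ is a $\mathrm{DPPP}(2c_\star Z(\dd z)e^{-2t}\dd t,\mathfrak D)$. The constant $c_\star$ and the law $\mathfrak D$ are those of the Dirichlet field, recalled in Proposition~\ref{prop:BL}. Moreover, for all $t\in\R$,
\[
  \lim_{N\to\infty}\P(M_N\leq m_N+t)=\E\Big(e^{-c_\star Z(D)e^{-2t}}\Big).
\]
\end{theorem}

The second result shows that the threshold $L=1$ cannot be raised, and gives the largest possible effect of a steeper boundary. For $L\geq1$, set
\begin{equation}
  \label{eqn:defv}
  \theta=2\arctan(1/L)\in(0,\pi/2]\qquad\text{and}\qquad v(L)=\frac{\pi}{\sqrt{\theta(\pi-\theta)}}.
\end{equation}
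Thus $\theta$ is the sharpest corner that an $L$-Lipschitz graph can make. We have $v(1)=2$, and $v(L)>2$ for $L>1$.

\begin{theorem}[Anomalous spreading]
\label{thm:anomalous}
Let $L\geq1$.
\begin{enumerate}
  \item If $D$ has slope $L$, then for all $\epsilon>0$ we have $\P\big(2-\epsilon\leq M_N/\log N\leq v(L)+\epsilon\big)\to1$.
  \item If $L>1$, there is a domain $D_L$ of slope $L$ such that, for every admissible approximation,
  \[
    \lim_{N\to\infty}M_N/\log N=v(L)\quad\text{in probability}.
  \]
\end{enumerate}
\end{theorem}

Let $\mathcal C_N$ be the time needed by the simple random walk on $G_N$, from any starting vertex, to visit all of $V_N$.

\begin{corollary}[Cover time]
\label{cor:cover}
In probability,
\[
  \lim_{N\to\infty}\frac{\mathcal C_N}{|D|(N\log N)^2}=
  \begin{cases}
    4/\pi&\text{if $D$ has slope $L\leq1$,}\\
    \pi/(\theta(\pi-\theta))>4/\pi&\text{if $D=D_L$ with $L>1$.}
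  \end{cases}
\]
\end{corollary}

\begin{remark}
Finitely many corners, however acute, are allowed in Theorem~\ref{thm:bulk}. The domain $D_L$ is polygonal away from one point. Its corners have angle $\theta<\pi/2$, and it is their number at small scales that raises the maximum.
\end{remark}

Section~\ref{sec:discuss} explains the heuristic and relates the results to earlier work. Section~\ref{sec:facts} gathers estimates on the DGFF and treats compact subsets of $D$. The comparison with a two-type branching random walk is built in Section~\ref{sec:tree}. Theorem~\ref{thm:bulk} is proved in Section~\ref{sec:proofBulk}, and Theorem~\ref{thm:anomalous} and Corollary~\ref{cor:cover} in Section~\ref{sec:proofAnomalous}.

\section{Discussion of the main results}
\label{sec:discuss}

We first describe the branching picture behind the two theorems. We then compare them with the literature and list some questions that remain open.

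\subsection{Associated optimization problem and heuristic}

Follow the local averages of $h$ around a point while the scale decreases, and use the logarithm of the inverse scale as time. This gives a branching process run for time $\log N$, in which the parameters of a particle depend on what the domain looks like at the current scale.
\begin{center}
\begin{tabular}{lccc}
  local picture & variance & branching rate & speed on its own\\ \hline
  half-plane (type $1$) & $2$ & $1$ & $2$\\
  plane (type $2$) & $1$ & $2$ & $2$\\
  tip of a wedge of angle $\theta$ & $2\pi/\theta$ & $0$ & $0$
\end{tabular}
\end{center}
A lineage that has left the boundary never sees it again, so the process is \emph{reducible}.

The idea we take from Belloum and Mallein \cite{BM} is to cut a lineage at the moment when it changes type. The first part is handled by a many-to-one formula, the second is replaced by the tail of a single-type maximum, and one sums over the time of the change. They distinguish in this way three regimes: domination of either type, and the \emph{anomalous spreading} studied by Biggins \cite{Big}, in which a combination of types is faster than each of them.

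Along a smooth boundary only types $1$ and $2$ occur. In the normalisation of \cite{BM} the parameters are $(\beta,\sigma^2)=(1/2,2)$, which lies on the critical line between the two regimes of domination. Changes of type at time $j$ then contribute $j^{-3/2}$, which is summable. Only early changes matter, and this is Theorem~\ref{thm:bulk}.

Now let the boundary carry $N^{1-s}$ teeth of size $N^s$ and angle $\theta$, and put $b=\pi/\theta$. A lineage may move at speed $a_1$ as a particle of type $1$, then at speed $a_2$ towards the tip of a tooth. The best height, divided by $\log N$, is
\[
  \max\Big\{(1-s)a_1+sa_2:\ s\in[0,1],\ |a_1|\leq2,\ (1-s)\Big(\frac{a_1^2}4-1\Big)+s\frac{a_2^2}{4b}\leq0\Big\}.
\]
If $b\leq2$, the optimum is $2$, at $s=0$. If $b>2$, it is $b/\sqrt{b-1}=v(L)$, at $s=\frac{b-2}{2(b-1)}$. The teeth therefore produce anomalous spreading exactly when they are acute.

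A general Lipschitz boundary has no well-defined types, since the angle changes with the point and the scale. We recover two types by working in conformal coordinates. All the geometry then enters through the derivative of the Riemann map, which fixes how long each family of type $2$ has to run. This derivative has a moment of order larger than $2$ when $L<1$.

\subsection{Relation to earlier work}

The critical lines of the phase diagram of \cite{BM} were later treated, for branching Brownian motion, by Ma and Ren \cite{MR}. Lemma~\ref{lem:chart} is an estimate of the same kind for a tree with inhomogeneous lifetimes. Comparing the DGFF with trees through Gaussian inequalities is a standard method, see \cite{BZ}. Here we need only upper bounds on resistances, and we obtain them up to an additive constant from a variational inequality. No asymptotics for the Green function near a staircase boundary are required.

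The Liouville measures of the free boundary field in the disc, including the critical one, were studied by Huang, Rhodes and Vargas \cite{HRV}. A doubling of the variance along a line also occurs for the characteristic polynomial of real i.i.d.\ matrices. Cipolloni and Landon \cite{CL} found the leading order of its maximum using an inhomogeneous branching structure.

The constant $4/\pi$ in Corollary~\ref{cor:cover} is the one obtained for the torus by Dembo, Peres, Rosen and Zeitouni \cite{DPRZ}. The link between cover times and the maximum of the DGFF that we use is due to Ding \cite{Ding} and Zhai \cite{Zhai}. Limit laws for the cover time have recently been given for wired domains by Louidor and Saglietti \cite{LS}, and for the torus by Zhou \cite{Zhou}. Neither setting has a reflecting boundary.

\subsection{Future developments}

For $L\geq1$ we obtain only the leading order. In particular, we do not know whether Theorem~\ref{thm:bulk} holds for every domain of slope exactly $1$. It would also be natural to look for a limit law for $\mathcal C_N$ when $L<1$. For fractal boundaries, the heuristic above suggests that the boundary wins.

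\begin{conjecture}
In the von Koch snowflake, $M_N/\log N$ converges in probability to a constant larger than $2$.
\end{conjecture}

\section{Preliminary results on the Gaussian free field}
\label{sec:facts}

In this section $D$ is any bounded connected Lipschitz domain. Throughout the article, $N$ is large, and $c,C$ are positive constants that may depend on $D$, on the constants in (A2) and (A3), and on the exponents $p$ and $\lambda$ chosen below. We write $a\asymp a'$ if $ca\leq a'\leq Ca$. For a function $u$ on $V_N$, we set $\mu(u)=\sum_x\mu(x)u(x)$ and $\br{u,f}_N=N^{-2}\sum_xu(x)f(x/N)$, and we write $\bar u$ for the mean of $u$ over $V_N$.

\subsection{Variance estimates}

For every signed measure $\mu$ on $V_N$ with total mass $0$,
\begin{equation}
  \label{eqn:variational}
  \Var\mu(h)=2\pi\sup\{\mu(u)^2:\cE(u)\leq1\}.
\end{equation}
In particular $\cR(x,y):=\Var(h_x-h_y)$ is $2\pi$ times the effective resistance. It is a metric, bounded by $2\pi$ times the graph distance. Hence a local averaging changes variances by an additive constant only.

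\begin{lemma}
\label{lem:smear}
Let $\mu,\nu$ be probability measures on $V_N$, with $\mu$ supported within graph distance $k$ of $x$. Then $\Var(h_x-\nu(h))\leq\Var(\mu(h)-\nu(h))+4\pi k$.
\end{lemma}

\begin{proof}
Extending $\cR$ bilinearly, we have $\Var(\mu(h)-\nu(h))=\cR(\mu,\nu)-\frac12\cR(\mu,\mu)-\frac12\cR(\nu,\nu)$, and likewise for $\delta_x$ in place of $\mu$. The triangle inequality gives $\cR(\delta_x,\nu)\leq\cR(\mu,\nu)+2\pi k$ and $\cR(\mu,\mu)\leq4\pi k$.
\end{proof}

Call a unit square of the lattice \emph{full} if its four sides belong to $E_N$. By (A2), every square that meets $\{d_N\geq\kappa+2\}$ is full. Cut the full squares along parallel diagonals, and let $\tilde u$ be the piecewise affine interpolation of $u$. The Dirichlet integral of $\tilde u$ on a square is half the sum of the squared increments of $u$ along its sides. Therefore
\begin{equation}
  \label{eqn:interpolation}
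  \int_{\text{full squares}}|\nabla\tilde u|^2\leq\cE(u).
\end{equation}

\begin{lemma}
\label{lem:global}
\begin{enumerate}
  \item Let $a\geq2$, and let $\mu$ be a probability measure on $V_N$ with $\max_x\mu(x)\leq aN^{-2}$. Then $\Var\mu(h)\leq C\log a$. In particular, $\Var h_x\leq C\log N$.
  \item If $f$ is Lipschitz with compact support in $D$, then $\Var\br{h,f}_N\to\Var\br{\Gamma,f}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $\partial D$ by finitely many open sets in which $D$ is the region above a Lipschitz graph, with upward unit vectors $e_k$. Let $\chi_k\geq0$ be smooth functions with compact supports in these sets, whose sum is $1$ near $\partial D$. In the $k$-th set, moving a point of $D$ near $\partial D$ by $te_k$ increases its distance to $\partial D$ by at least $ct$. So if $C_0$ is large enough, the diffeomorphism $\Phi_N=\mathrm{id}+C_0N^{-1}\sum_k\chi_ke_k$ satisfies
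\[
  \{d_N\geq C\}\subset N\Phi_N(D)\subset\{d_N\geq\kappa+2\},\qquad\|\Phi_N-\mathrm{id}\|_{C^1}\leq C/N.
\]
Let $u$ satisfy $\cE(u)\leq1$, and set $v=\tilde u(N\Phi_N(\cdot))$. By \eqref{eqn:interpolation}, $\int_D|\nabla v|^2\leq1+C/N$. Adding a constant to $u$, we assume that $\int_Dv=0$.

By (A3), each vertex $x$ is at bounded graph distance from a unit square contained in $N\Phi_N(D)$, and $u(x)$ differs by at most $C$ from the mean of $\tilde u$ on that square. Hence $\mu(u)=\int_Dv\varrho+O(1)$, where $\varrho$ is a probability density bounded by $Ca$. Trudinger's inequality \cite{Tru} states that $\|v\|_{L^r(D)}\leq C\sqrt r\,\|\nabla v\|_{L^2(D)}$ for $r\geq2$. Using H\"older's inequality with $r=2+\log a$, we get $|\mu(u)|\leq C\sqrt{\log a}$. This bound also applies to the uniform measure on $V_N$. As $\bar h=0$, the first claim follows from \eqref{eqn:variational}.

Taking point masses for $\mu$ gives $\max|u|\leq C\sqrt{\log N}$. There are $O(N)$ vertices with $d_N\leq C$, and the interpolation of the indicator of any other vertex has integral $1$. So for each Lipschitz function $g$ on $\overline D$,
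\[
  \br{u,g}_N=\int_Dvg+O\big(N^{-1}\sqrt{\log N}\big),
\]
uniformly in $u$. With $g=f$ and $g=1$ this gives $\br{u-\bar u,f}_N=\int_Dvf+o(1)$, whence $\limsup\Var\br{h,f}_N\leq\Var\br{\Gamma,f}$. Conversely, if $w$ is smooth on $\R^2$, then $\cE(w(\cdot/N))\to\int_D|\nabla w|^2$. Such functions are dense in $H^1(D)$, and using them in \eqref{eqn:variational} gives the matching lower bound.
\end{proof}

We use two Gaussian inequalities, see \cite[Chapter 2]{AT}. The Borell--TIS inequality and Lemma~\ref{lem:global} give, for all $\cX\subset V_N$ and $t>0$,
\begin{equation}
  \label{eqn:borell}
  \P\Big(\big|\max_\cX h-\E\max_\cX h\big|\geq t\Big)\leq2e^{-ct^2/\log N}.
\end{equation}
The Sudakov--Fernique inequality states that $\E\max X\leq\E\max Y$ if $X,Y$ are Gaussian vectors with the same means and $\Var(X_i-X_j)\leq\Var(Y_i-Y_j)$ for all $i,j$. If $X,Y$ are centred and also $\Var X_i\leq\Var Y_i$ for all $i$, we may add to both a coordinate equal to a constant $a$. This yields
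\begin{equation}
  \label{eqn:SF}
  \E(\max X-a)_+\leq\E(\max Y-a)_+\quad\text{for all }a\in\R.
\end{equation}

\subsection{The extremal process away from the boundary}

Let $h^0$ be the DGFF on $V_N^\circ=\{x\in\Z^2:d_N(x)>\kappa\}$ with value $0$ outside, and let $\eta^0_N$ be its extremal process. Let $\Gamma^0$ be the continuum Dirichlet field in $D$, and $Z^0$ its critical Liouville measure, defined as in \eqref{eqn:defZ}. This measure a.s.\ charges every non-empty open subset of $D$. Adding a continuous function $g$ to the field multiplies it by $e^{2g}$. In our normalisation, the results of Biskup and Louidor read as follows. The convergence is from \cite{BL18}, and the identification of the intensity is from \cite{BL20}, together with \cite{JS,Pow} for the choice of approximation in \eqref{eqn:defZ}.

\begin{proposition}
\label{prop:BL}
There exist $c_\star>0$ and a law $\mathfrak D$ on locally finite point measures on $(-\infty,0]$ with an atom at $0$, such that $\eta_N^0$ converges vaguely in law to $\eta^0$, a $\mathrm{DPPP}(2c_\star Z^0(\dd z)e^{-2t}\dd t,\mathfrak D)$. Moreover, $\max h^0-m_N$ is tight.
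\end{proposition}

We transfer this result to the free boundary field on compact subsets of $D$. Our normalisation involves the mean of the field, so we need the joint convergence of this mean and of the extremal process. A result of this kind is proved in \cite{LS}; we include a short argument.

\begin{proposition}
\label{prop:interior}
The point measure $\eta_N$ converges in law to $\eta$ for the vague topology on $D\times\R$. For every compact $K\subset D$, the sequence $(\max_{x\in NK}h_x-m_N)_+$ is tight.
\end{proposition}

\begin{proof}
Pin the field at a vertex outside $V_N^\circ$, apply the Gibbs--Markov property in $V_N^\circ$, and subtract the mean. This gives
\begin{equation}
  \label{eqn:markov}
  h=h^0-X_N+H_N,\qquad X_N=\overline{h^0},
\end{equation}
where $H_N$ is a centred Gaussian field, independent of $h^0$ and discrete harmonic on $V^\circ_N$. Let $X$ be the mean of $\Gamma^0$ over $D$.

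We first study $H_N$. Let $K\subset D$ be compact, $\epsilon$ small and $x\in NK$. Then $H_N(x)=\mu(H_N)$, where $\mu$ is the average, over the integers $r\in[\epsilon N,2\epsilon N]$, of the exit distributions from the discs $B(x,r)$ of the random walk started at $x$. Each exit distribution gives mass $O(1/r)$ to a vertex \cite[Section 1.7]{Law}, so $\max\mu\leq C_KN^{-2}$. By independence and Lemma~\ref{lem:global}, $\Var H_N(x)\leq\Var\mu(h)\leq C_K$. The interior gradient estimate for discrete harmonic functions now shows that $H_N(N\cdot)$ is tight for locally uniform convergence, and that its limit points are harmonic Gaussian fields. By Lemma~\ref{lem:global} and the classical convergence of the Dirichlet Green function,
\[
  \lim_{N\to\infty}\Var\br{H_N,f}_N=\Var\br{\Gamma,f}-\Var\br{\Gamma^0-X,f}
\]
for Lipschitz $f$ with compact support in $D$. Hence $H_N(N\cdot)$ converges in law to a field $H$. If $H$ is taken independent of $(\Gamma^0,\eta^0)$, then $\Gamma^0-X+H$ has the law of $\Gamma$, and its critical measure is $Z=e^{2(H-X)}Z^0$.

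Next, we show that $(X_N,\eta^0_N)$ converges in law to $(X,\eta^0)$, where $\eta^0$ is sampled from $Z^0$ conditionally on $\Gamma^0$. The function $g_N(x)=\operatorname{Cov}(h^0_x,X_N)$ is $\pi/(2|V_N|)$ times the mean exit time from $V_N^\circ$. So $g_N(N\cdot)$ converges locally uniformly to $g=\operatorname{Cov}(\Gamma^0(\cdot),X)$, and $\Var X_N\to\Var X$. Let $a\in\R$, and let $\phi\geq0$ be continuous with compact support in $D\times\R$. Write $\phi_a(z,t)=\phi(z,t+ag(z))$. By the Cameron--Martin formula and Proposition~\ref{prop:BL},
\[
  \E\big(e^{aX_N-\br{\eta^0_N,\phi}}\big)
  =e^{\frac{a^2}2\Var X_N}\,\E\Big(e^{-\sum_x\phi(x/N,\;h^0_x+ag_N(x)-m_N)}\Big)
  \longrightarrow e^{\frac{a^2}2\Var X}\,\E\big(e^{-\br{\eta^0,\phi_a}}\big).
\]
Shifting the atoms of $\eta^0$ by $ag$ has the same effect in law as multiplying $Z^0$ by $e^{2ag}$, that is, as adding $ag$ to $\Gamma^0$. By the Cameron--Martin formula for $\Gamma^0$, the limit equals $\E(e^{aX-\br{\eta^0,\phi}})$. This proves the joint convergence.

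By \eqref{eqn:markov}, $\eta_N$ converges to the process $\eta^0$ shifted by $H-X$, which has the law of $\eta$. The tightness statement follows from \eqref{eqn:markov} and Proposition~\ref{prop:BL}.
\end{proof}

\section{Comparison with a two-type branching random walk}
\label{sec:tree}

From now on $D$ has slope $L$, and we fix an exponent $p$ with
\begin{equation}
  \label{eqn:defp}
  1<p<p^*:=\frac{\pi}{2\arctan L}.
\end{equation}
Note that $p^*>2$ if and only if $L<1$. An \emph{epigraph} is the open region above the graph of an $L$-Lipschitz function on $\R$, in some orthonormal coordinates.

\subsection{Conformal charts}

Let $\Hp$ be the upper half-plane and $U=\Hp\cap B(0,4)$. A \emph{box} of generation $|Q|=j\geq0$ is a set $Q=I\times(2^{-j-1},2^{-j}]$, where $I$ is one of the $2^j$ dyadic subintervals of $[-\frac12,\frac12)$ of length $2^{-j}$. Inclusion of the intervals organises the boxes into a binary tree. We write $w_Q$ for the centre of $Q$.

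\begin{lemma}
\label{lem:conformal}
There is $\Lambda=\Lambda(L)\geq1$ with the following property. For every epigraph $\Omega$, every $z\in\partial\Omega$ and $R>0$, there is a conformal map $\Psi$ from $\Hp$ onto $\Omega$ such that, setting
\[
  \rho_Q=|\Psi'(w_Q)|/R\qquad\text{and}\qquad d_Q=2^{-|Q|}R\rho_Q,
\]
we have:
\begin{enumerate}
  \item $\Psi^{-1}(\Omega\cap B(z,R))\subset B(0,\frac12)$, $\ \Psi(U)\subset B(z,\Lambda R)$, and $|\Psi'|\asymp R$ on $B(2\mathrm i,\frac12)$;
  \item for $w\in Q$, $\dist(\Psi(w),\partial\Omega)\asymp d_Q$, and $|\Psi'|\asymp2^{|Q|}d_Q$ on $B(w,\frac12\operatorname{Im}w)$;
  \item $d_Q\geq cR4^{-|Q|}$, and $\sum_{|Q|=j}2^{-j}\rho_Q^p\leq C$ for all $j\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\Psi$ with $\Psi(0)=z$ and $\Psi(\infty)=\infty$. We use two classical facts. First, $\Psi$ extends to a quasiconformal, hence quasisymmetric, map of the plane, with distortion depending only on $L$, see \cite{Ahl}. Second, in the coordinates in which $\Omega$ is an epigraph, $|\arg\Psi'|\leq\arctan L$, see \cite{Ken}.

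Composing with a dilation of $\Hp$, we may assume that $|\Psi(\mathrm i)-z|=\Lambda_1R$. If $\Lambda_1$ is large enough in terms of $L$, quasisymmetry gives the two inclusions, and also $\dist(\Psi(\mathrm i),\partial\Omega)\asymp R$. The rest of the first two claims follows from Koebe's distortion theorem.

By \eqref{eqn:defp}, the function $F=\operatorname{Re}((\Psi')^p)$ is positive and harmonic on $\Hp$, with $F\asymp|\Psi'|^p$. Harnack's inequality gives $F(w_Q)\geq c2^{-|Q|}F(2\mathrm i)$, so $\rho_Q\geq c2^{-|Q|}$. A positive harmonic function dominates the Poisson integral of its values on a horizontal line. Hence $\int_{-1/2}^{1/2}F(t+\mathrm iy)\,\dd t\leq CF(2\mathrm i)\leq CR^p$ for $0<y\leq1$. Taking $y=\frac342^{-j}$ and using the second claim gives the moment bound.
\end{proof}

Fix large constants $k_0$ and $R_0$. A \emph{chart of size $R\geq R_0$} consists of an epigraph $\Omega$, a point $z\in\partial\Omega$, a set $\cX\subset V_N$ and a map $x\mapsto x'$ from $\cX$ to $V_N$, such that:
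\begin{itemize}
  \item every unit square of the lattice that meets $\Omega\cap B(z,\Lambda R)$ is full;
  \item $x'\in\Omega\cap B(z,R)$, $\ \dist(x',\partial\Omega)\geq2$, and $x'$ is within graph distance $k_0$ of $x$.
\end{itemize}
Let $\Sigma$ be the set of endpoints of the arcs that form $\partial D$. For $i\geq1$, let $A_i$ be the set of vertices whose distance to $N\Sigma$ lies in $(2^{-i-1}N,2^{-i}N]$. Let $A_0$ be the set of vertices at distance larger than $N/2$ from $N\Sigma$.

\begin{lemma}
\label{lem:cover}
There is a constant $R_1$ such that, whenever $2^{-i}N\geq R_1$, the set $A_i$ is covered by the sets $\cX$ of at most $C$ charts, with sizes in $[c2^{-i}N,2^{-i}N]$. In each of these charts, either $d_N\geq c2^{-i}N$ on $\cX$, or $\dist(x',\partial\Omega)\leq d_N(x)+k_0$ for all $x\in\cX$. The number of vertices that belong to none of these sets $A_i$ is bounded.
\end{lemma}

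\begin{proof}
Two nearby points of a Lipschitz boundary are joined by a sub-arc whose diameter is comparable to their distance. So there is $c_1>0$ such that, for $\zeta\in\partial D\setminus\Sigma$, the domain $D$ coincides with an epigraph in $B(\zeta,c_1\dist(\zeta,\Sigma))$. Let $R=c_22^{-i}N$, with $c_2$ small compared with $c_1/\Lambda$.

The vertices of $A_i$ with $d_N\leq R/4$ are covered by a bounded number of sets $\cX=V_N\cap B(z_0,R/2)$, where $z_0\in\partial(ND)$ and $ND$ coincides with an epigraph $\Omega_0$ in $B(z_0,2\Lambda R)$. Obtain $\Omega$ and $z$ by translating $\Omega_0$ and $z_0$ upwards by $k=(\kappa+2)\sqrt{1+L^2}$. Then $d_N\geq\kappa+2$ on $\Omega\cap B(z,\Lambda R)$, so the squares that meet this set are full. By (A3), we can choose $x'$ at bounded graph distance from $x$ with $d_N(x')\geq k+2$. This defines a chart of size $R$ satisfying the second alternative.

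The other vertices of $A_i$ are covered by a bounded number of discs of radius $R'/4$ centred at such vertices, where $R'=R/(16\Lambda)$. For each disc, let $\Omega$ be a half-plane containing it, whose boundary is at distance $R'/2$ from the centre. Let $z$ be the point of $\partial\Omega$ closest to the centre, and $x'=x$. This is a chart of size $R'$, as $d_N\geq R/8$ on $B(z,\Lambda R')$. Finally, the vertices left over are within distance $R_1$ of $N\Sigma$.
\end{proof}

\subsection{The two-type process attached to a chart}

Fix a chart of size $R$, and the map $\Psi$ of Lemma~\ref{lem:conformal}. For $x\in\cX$, let $w_x=\Psi^{-1}(x')$, and let $Q(x)$ be the box containing $w_x$. Let $\cQ$ be the set of these boxes. As $\dist(x',\partial\Omega)\geq2$, we have $d_Q\geq c$ for $Q\in\cQ$. We set
\begin{equation}
  \label{eqn:tau}
  \tau_Q=\max(0,\lceil\log_2d_Q\rceil)=\log_2R-|Q|+\log_2\rho_Q+O(1),\qquad Q\in\cQ.
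\end{equation}

The particles of type $1$ are the boxes. Their positions $(S_Q)$ form a binary branching random walk started at $0$, with centred Gaussian steps of variance $2\log2$. Each $Q\in\cQ$ also starts an independent family of type $2$. This is a branching random walk with four children per particle and centred Gaussian steps of variance $\log2$. It runs for $\tau_Q+\tau_*$ generations, where $\tau_*$ is a constant. We write $M_Q$ for the maximal displacement in its last generation.

\begin{proposition}
\label{prop:comparison}
If $\tau_*$ is large enough, then for every chart there is a probability measure $\nu$ on $V_N$ with $\max\nu\leq CR^{-2}$ such that, for all non-empty $\cX'\subset\cX$ and all $a\in\R$,
\[
  \E\Big(\max_{x\in\cX'}h_x-\nu(h)-a\Big)_+\leq\E\Big(\max_{x\in\cX'}\big(S_{Q(x)}+M_{Q(x)}\big)-a\Big)_+.
\]
\end{proposition}

\begin{proof}
By \eqref{eqn:interpolation} and conformal invariance, $\int_U|\nabla(\tilde u\circ\Psi)|^2\leq\cE(u)$ for every function $u$ on $V_N$. Let $\sigma$ be a signed measure with compact support in $U$, total mass $0$ and finite logarithmic energy. By \eqref{eqn:variational},
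\begin{equation}
  \label{eqn:domination}
  \Var\int\tilde h\circ\Psi\,\dd\sigma\leq2\pi\sup\Big\{\Big(\int v\,\dd\sigma\Big)^2:\int_U|\nabla v|^2\leq1\Big\}=\iint K\,\dd\sigma\,\dd\sigma.
\end{equation}
Here $K$ is the Neumann kernel of the half-disc,
\[
  K(w,w')=-\log|w-w'|-\log|w-\overline{w'}|-\log|16-w\overline{w'}|-\log|16-ww'|,
\]
whose last two terms are bounded when $|w|,|w'|\leq3$.

Let $\sigma_*$ be the uniform law on the disc $B(2\mathrm i,\frac12)$, and define $\nu$ by $\nu(u)=\int\tilde u\circ\Psi\,\dd\sigma_*$. By Lemma~\ref{lem:conformal}, $\max\nu\leq CR^{-2}$. For $x\in\cX$ with $Q=Q(x)$, let $\sigma_x$ be the uniform law on the circle with centre $w_x$ and radius $c_02^{-|Q|-\tau_Q}$. If $c_0\leq1/8$ is small enough, $\Psi$ maps this circle into $B(x',1)$. Therefore $\int\tilde u\circ\Psi\,\dd\sigma_x=\mu_x(u)$, for a probability measure $\mu_x$ supported within graph distance $k_0+2$ of $x$.

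Divide each $Q\in\cQ$ into four congruent rectangles, and repeat this $\tau_Q$ times. We identify the rectangles with the first $\tau_Q$ generations of the family of type $2$ started by $Q$. Let $Y^0_x$ be the sum of $S_{Q(x)}$ and of the displacement of the last rectangle that contains $w_x$. Evaluating $K$ on a circle gives
\[
  \iint K\,\dd\sigma_x\,\dd\sigma_x=(2|Q|+\tau_Q)\log2+O(1)=\Var Y^0_x+O(1).
\]
We claim that
\[
  \iint K\,\dd\sigma_x\,\dd\sigma_y\geq\operatorname{Cov}(Y_x^0,Y_y^0)-C.
\]
Suppose first that $Q(x)\neq Q(y)$, and that their last common ancestor has generation $j$. The covariance is then $2j\log2$, while $|w-w'|$ and $|w-\overline{w'}|$ are at most $C2^{-j}$ on the two circles. Suppose next that $Q(x)=Q(y)$ has generation $j$, and that the last rectangle containing both $w_x$ and $w_y$ has depth $l$. The covariance is then $(2j+l)\log2$, while $|w-w'|\leq C2^{-j-l}$ and $|w-\overline{w'}|\leq C2^{-j}$. This proves the claim. The integrals of $K$ against $\sigma_*\otimes\sigma_*$ and $\sigma_*\otimes\sigma_x$ are bounded.

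Apply \eqref{eqn:domination} to $\sigma_x-\sigma_y$ and to $\sigma_x-\sigma_*$, then use Lemma~\ref{lem:smear}. We obtain a constant $C_1$ such that
\begin{equation}
  \label{eqn:increments}
  \Var(h_x-h_y)\leq\Var(Y^0_x-Y^0_y)+C_1,\qquad\Var(h_x-\nu(h))\leq\Var Y^0_x+C_1.
\end{equation}
The extra $\tau_*$ generations serve to absorb $C_1$. The image under $\Psi$ of a rectangle of depth $\tau_Q$ has bounded diameter, so this rectangle contains $w_x$ for a bounded number of $x\in\cX$. If $\tau_*$ is large enough, we can assign to these $x$ descendants of the rectangle, $\tau_*$ generations later, whose ancestral lines are distinct during the last $\lceil C_1/\log2\rceil$ generations. Let $Y_x\leq S_{Q(x)}+M_{Q(x)}$ be the position of the particle assigned to $x$. Then \eqref{eqn:increments} holds with $Y$ in place of $Y^0$ and $0$ in place of $C_1$. We conclude by \eqref{eqn:SF}.
\end{proof}

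\subsection{Many-to-one estimates}

For a family of type $2$, we use the standard bound on the tail of the maximum of a branching random walk, see e.g.\ \cite{Hu}. It states that the maximum in generation $\tau$ exceeds $2\tau\log2-\frac34\log(1+\tau)$ by $t\geq0$ with probability at most $C(1+t)e^{-2t}$. Thus for $0<\lambda<2$ and all $t\in\R$,
\begin{equation}
  \label{eqn:tail2}
  \P\Big(M_Q\geq2\tau_Q\log2-\tfrac34\log(1+\tau_Q)+t\Big)\leq Ce^{-\lambda t}.
\end{equation}
For the particles of type $1$, we set $W_Q=2|Q|\log2-S_Q$.

\begin{lemma}
\label{lem:mto}
Let $\lambda>1$ and $k\geq0$, and let $B_k$ be the event that $W_Q\geq-k$ for every box $Q$. Then $\P(B_k^c)\leq e^{-k}$, and for every box $Q$ of generation $j$,
\[
  \E\big(e^{-\lambda W_Q}\mathbf 1_{B_k}\big)\leq C2^{-j}(1+k)e^{(\lambda-1)k}(1+j)^{-3/2}.
\]
\end{lemma}

\begin{proof}
The process $\sum_{|Q|=j}e^{-W_Q}$ is a non-negative martingale started at $1$, and Doob's inequality gives the first claim. Under the probability measure with density $2^je^{-W_Q}$, the values of $W$ along the ancestral line of $Q$ form a centred Gaussian random walk $(\omega_i)_{i\leq j}$. So the expectation is at most $2^{-j}\E(e^{-(\lambda-1)\omega_j};\min_{i\leq j}\omega_i\geq-k)$. The ballot theorem (see e.g.\ \cite{AS}) gives, for $l\geq0$,
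\[
  \P\Big(\min_{i\leq j}\omega_i\geq-k,\ \omega_j+k\in[l,l+1]\Big)\leq C(1+k)(1+l)(1+j)^{-3/2}.
\]
It remains to sum over the integers $l$.
\end{proof}

\section{Proof of Theorem~\ref{thm:bulk}}
\label{sec:proofBulk}

In this section $L<1$. We fix $p\in(2,p^*)$ and $\lambda$ with $1<\lambda<\min(p/2,4/3)$, and we write $m_R$ for \eqref{eqn:mN} with $R$ in place of $N$. The proof has three steps.
\begin{enumerate}
  \item In one chart, the families of type $2$ that are born late do not reach the level $m_R$.
  \item Summing over charts, no vertex close to $\partial(ND)$ reaches the level $m_N$.
  \item The extremal process is therefore the one given by Proposition~\ref{prop:interior}.
\end{enumerate}

\begin{lemma}
\label{lem:chart}
Consider a chart of size $R$. For $\delta\in(0,1]$, set $\cX_\delta=\{x\in\cX:\dist(x',\partial\Omega)\leq\delta R\}$, so that $\cX_1=\cX$. Then for all $t\in\R$,
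\[
  \P\Big(\max_{x\in\cX_\delta}h_x-\nu(h)\geq m_R+t\Big)\leq C\sqrt\epsilon\,e^{-\lambda t/2},\qquad\text{where }\epsilon=\frac1{\sqrt{\log(2/\delta)}}+\frac1{\sqrt{\log R}}.
\]
\end{lemma}

\begin{proof}
Let $Y^*=\max_{x\in\cX_\delta}(S_{Q(x)}+M_{Q(x)})$ and $n=\log_2R$. By Lemma~\ref{lem:conformal}, for $x\in\cX_\delta$ we have $|Q(x)|\geq J$, where $J=\max(0,\frac12\log_2(1/\delta)-C)$.

We condition on the particles of type $1$ and estimate each family of type $2$. By \eqref{eqn:tau}, for $Q\in\cQ$,
\[
  m_R-S_Q=2\tau_Q\log2-\tfrac34\log(1+\tau_Q)+W_Q-2\log\rho_Q-\tfrac34\log\frac n{1+\tau_Q}+O(1).
\]
Setting $\alpha=3\lambda/4<1$, the bound \eqref{eqn:tail2} therefore gives
\[
  \P\big(S_Q+M_Q\geq m_R+t\,\big|\,S\big)\leq Ce^{-\lambda t}e^{-\lambda W_Q}\rho_Q^{2\lambda}\Big(\frac n{1+\tau_Q}\Big)^\alpha.
\]
If $|Q|=j$, then \eqref{eqn:tau} also shows that $1+|n-j|\leq C(1+\tau_Q)(1+|\log\rho_Q|)$. As $2\lambda<p$, it follows that
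\[
  \rho_Q^{2\lambda}\Big(\frac n{1+\tau_Q}\Big)^\alpha\leq C(1+\rho_Q^p)\Big(\frac n{1+|n-j|}\Big)^\alpha.
\]
We now sum over the box at which the type changes. By Lemma~\ref{lem:mto} and the moment bound in Lemma~\ref{lem:conformal}, for all $k\geq0$,
\[
  \P(Y^*\geq m_R+t)\leq e^{-k}+Ce^{-\lambda t}(1+k)e^{(\lambda-1)k}\sum_{j\geq J}(1+j)^{-3/2}\Big(\frac n{1+|n-j|}\Big)^\alpha.
\]
The terms with $j\notin(n/2,2n)$ add up to at most $C(1+J)^{-1/2}$. The others add up to at most $Cn^{-3/2}n^\alpha n^{1-\alpha}=Cn^{-1/2}$. Hence
\[
  \P(Y^*\geq m_R+t)\leq e^{-k}+Ce^k\epsilon e^{-\lambda t}.
\]
If $\epsilon e^{-\lambda t}<1$, we choose $k$ with $e^{-2k}=\epsilon e^{-\lambda t}$ and get $\P(Y^*\geq m_R+t)\leq C\sqrt\epsilon e^{-\lambda t/2}$. Otherwise this bound is trivial. Integrating it gives $\E(Y^*-m_R-t+1)_+\leq C\sqrt\epsilon e^{-\lambda t/2}$. We conclude by Proposition~\ref{prop:comparison} and Markov's inequality.
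\end{proof}

We next put the charts together. Near a corner there are only boundedly many charts at each scale, which is too few to compensate for their smaller size.

\begin{lemma}
\label{lem:boundary}
For all $A>0$, we have
\[
  \lim_{\delta\to0}\limsup_{N\to\infty}\P\big(\exists x\in V_N:\ d_N(x)\leq\delta N,\ h_x\geq m_N-A\big)=0.
\]
\end{lemma}

\begin{proof}
We use the covering of Lemma~\ref{lem:cover}. The vertices left over are bounded in number and have variance at most $C\log N$, so they can be ignored.

Consider a chart used for $A_i$, of size $R\asymp2^{-i}N$. As $\log N/\log R\leq C(1+i)$ and $2\log2>1$, we have $m_R\leq m_N-i+C$. Also $\max\nu\leq C4^iN^{-2}$, so $\Var\nu(h)\leq C(1+i)$ by Lemma~\ref{lem:global}. Using Lemma~\ref{lem:chart} with $\delta=1$,
\[
  \P\Big(\max_\cX h\geq m_N-A\Big)\leq\P\big(\nu(h)\geq i/2\big)+\P\Big(\max_\cX h-\nu(h)\geq m_R+i/2-A-C\Big)\leq C_Ae^{-ci}.
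\]
Thus for every $i_0$, the charts with $i>i_0$ contribute at most $C_Ae^{-ci_0}$ in total.

There are at most $C(1+i_0)$ charts with $i\leq i_0$. If $\delta$ is small enough in terms of $i_0$, only those satisfying the second alternative of Lemma~\ref{lem:cover} meet $\{d_N\leq\delta N\}$. In such a chart, for $N$ large, the vertices with $d_N\leq\delta N$ belong to $\cX_{\delta'}$, where $\delta'=C2^{i_0}\delta$. For any $B>0$, its contribution is at most
\[
  \P(\nu(h)\geq B)+Ce^{\lambda(A+B)/2}\Big((\log(2/\delta'))^{-1/4}+(\log R)^{-1/4}\Big).
\]
We let $N\to\infty$, then $\delta\to0$, then $B\to\infty$, and finally $i_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bulk}]
By Lemma~\ref{lem:boundary} and Proposition~\ref{prop:interior}, the sequence $(M_N-m_N)_+$ is tight. The set $D\times(t,\infty)$ is open, so the vague convergence gives
\[
  \liminf_{N\to\infty}\P(M_N>m_N+t)\geq\P\big(\eta(D\times(t,\infty))>0\big)=1-\E\Big(e^{-c_\star Z(D)e^{-2t}}\Big).
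\]
Letting $t\to\infty$ shows that $Z(D)<\infty$ a.s. In particular, $\eta$ has finitely many atoms above any level. Moreover $Z(D)>0$, since $Z$ has a positive density with respect to $Z^0$.

Let $\phi\in\mathcal T$. Let $\chi_\delta:D\to[0,1]$ be continuous, with compact support, and equal to $1$ at distance at least $\delta$ from $\partial D$. By the two statements of Proposition~\ref{prop:interior}, $\br{\eta_N,\chi_\delta\phi}$ converges in law to $\br{\eta,\chi_\delta\phi}$. By Lemma~\ref{lem:boundary},
\[
  \lim_{\delta\to0}\limsup_{N\to\infty}\P\big(\br{\eta_N,\phi}\neq\br{\eta_N,\chi_\delta\phi}\big)=0.
\]
As $\br{\eta,\chi_\delta\phi}\to\br{\eta,\phi}$ a.s.\ when $\delta\to0$, we conclude that $\br{\eta_N,\phi}$ converges in law to $\br{\eta,\phi}$. For fixed $t$, the process $\eta$ has a.s.\ no atom at height $t$. So the number of atoms of $\eta_N$ above $t$ converges in law, which gives the limit of $\P(M_N\leq m_N+t)$.
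\end{proof}

\section{The maximum in the anomalous spreading case}
\label{sec:proofAnomalous}

We now assume that $L\geq1$, and write $b=\pi/\theta\geq2$. Since $\theta=\pi-2\arctan L$, we have $p^*=b/(b-1)\in(1,2]$ and
\begin{equation}
  \label{eqn:vp}
  v(L)=\frac b{\sqrt{b-1}}=\frac{p^*}{\sqrt{p^*-1}}.
\end{equation}
As in the anomalous regime of \cite{BM}, the upper bound needs no barrier. It is a first moment estimate, in which the same exponent $\lambda$ is used for both types.

\begin{lemma}
\label{lem:upper}
Let $1<p<p^*$ and $0<\lambda<\sqrt{p-1}$. In every chart of size $R$, we have $\E\max_\cX h\leq\frac p\lambda\log R+C$.
\end{lemma}

\begin{proof}
Note that $\lambda<1$ and $2\lambda<p$. For $Q\in\cQ$ we have $d_Q\geq c$, so \eqref{eqn:tail2}, used with the exponent $3/2$, gives $\E e^{\lambda M_Q}\leq Cd_Q^{2\lambda}\leq Cd_Q^p$. Also $\E e^{\lambda S_Q}=2^{\lambda^2|Q|}$. Let $Y^*=\max_{Q\in\cQ}(S_Q+M_Q)$. By Lemma~\ref{lem:conformal},
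\[
  \E e^{\lambda Y^*}\leq C\sum_{j\geq0}2^{\lambda^2j}\sum_{|Q|=j}d_Q^p\leq CR^p\sum_{j\geq0}2^{(\lambda^2+1-p)j}\leq CR^p.
\]
By Jensen's inequality, $\E(Y^*)_+\leq\frac p\lambda\log R+C$. As $\E\nu(h)=0$, the claim follows from Proposition~\ref{prop:comparison} with $a=0$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:anomalous}]
By Lemma~\ref{lem:cover}, $V_N$ is covered by $O(\log N)$ charts of size at most $N$ and a bounded number of single vertices. Lemma~\ref{lem:upper} and \eqref{eqn:borell} show that $M_N\leq(p/\lambda+\epsilon)\log N$ with probability tending to $1$. By \eqref{eqn:vp}, the ratio $p/\lambda$ can be made arbitrarily close to $v(L)$. The lower bound follows from Proposition~\ref{prop:interior}, because $\eta$ is a.s.\ non-empty.
\end{proof}

We turn to the construction of $D_L$, for $L>1$. Define an $L$-Lipschitz function by
\[
  g(t)=-L\dist\big(t,2^{-i^2}\Z\big)\quad\text{for }t\in[2^{-i},2^{-i+1}],\ i\geq1,
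\]
and $g=0$ outside $(0,1]$. The domain
\[
  D_L=\{(t,y):|t|<2,\ g(t)<y<1\}
\]
has slope $L$. Over the interval $[2^{-i},2^{-i+1}]$ it has $2^{i^2-i}$ teeth, of width $2^{-i^2}$ and interior angle $\theta$.

Let $s=\frac{b-2}{2(b-1)}$. Given $N$, we use the teeth of index $i=\lfloor\sqrt{(1-s)\log_2N}\rfloor$, and set
\[
  \ell=N2^{-i^2}=N^{s+o(1)},\qquad K=\lfloor2^{i^2-i}/10\rfloor=N^{1-s+o(1)}.
\]
Let $z_0,\dots,z_{K-1}$ be consecutive tips of these teeth in $ND_L$, taken in the middle third of the row. By (A2), there are vertices $x_k\in V_N$ with $|x_k-z_k|\leq C$.

\begin{lemma}
\label{lem:teeth}
For $k\neq k'$, we have $\Var(h_{x_k}-h_{x_{k'}})\geq4b\log\ell+4\log|k-k'|-C$.
\end{lemma}

\begin{proof}
Let $\Delta=|k-k'|\ell/3$. Put $\vartheta(r)=\theta$ for $r\leq\ell/2$ and $\vartheta(r)=\pi$ for $r>\ell/2$. Within distance $\ell/2$ of $z_k$, the set $N\overline{D_L}$ is a wedge of angle $\theta$. Within distance $K\ell$, it lies in the half-plane above $z_k$. Define
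\[
  F(r)=\int_{\max(r,1)}^{\Delta}\frac{\dd t}{t\vartheta(t)}\quad\text{for }r\leq\Delta,\qquad F(r)=0\quad\text{for }r>\Delta,
\]
and $u_k(x)=F(|x-z_k|)$. We have $F(0)=\theta^{-1}\log\ell+\pi^{-1}\log|k-k'|+O(1)$, and
\[
  \cE(u_k)\leq\int_1^\Delta F'(r)^2\,r\vartheta(r)\,\dd r+C=F(0)+C.
\]
Indeed, replacing the sum over edges by an integral costs $O(r^{-3})$ for each edge at distance $r$ from $z_k$. The exceptions are the edges next to the sides of the wedge, to the boundary of the half-plane, or to the circles of radii $1$, $\ell/2$ and $\Delta$, which cost $O(r^{-2})$ each. Both errors have bounded sums.

No edge meets the supports of both $u_k$ and $u_{k'}$. So $u=u_k-u_{k'}$ satisfies $\cE(u)\leq2F(0)+C$ and $u(x_k)-u(x_{k'})\geq2F(0)-C$. By \eqref{eqn:variational}, $\Var(h_{x_k}-h_{x_{k'}})\geq4\pi F(0)-C$.
\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:anomalous}]
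Fix an integer $q\geq2$, and let $J=\lfloor\log K/\log(2q)\rfloor$. Consider the integers
\[
  k=\sum_{j=0}^{J-1}2a_j(2q)^j<K,\qquad a_j\in\{0,\dots,q-1\}.
\]
Reading the digits from the most significant one, we identify them with the leaves of a $q$-ary tree of height $J$. If $j$ is the largest index at which the digits of $k$ and $k'$ differ, then $|k-k'|\geq(2q)^j$.

Let $(Y_k)$ be the branching random walk on this tree with centred Gaussian steps of variance
\[
  \varsigma^2=2\log(2q)+\frac{2b\log\ell-C_q}{J}.
\]
If the constant $C_q$ is large enough, then for $N$ large, Lemma~\ref{lem:teeth} gives
\[
  \Var(Y_k-Y_{k'})=2(j+1)\varsigma^2\leq4(j+1)\log(2q)+4b\log\ell-2C_q\leq\Var(h_{x_k}-h_{x_{k'}}).
\]
By the Sudakov--Fernique inequality and the classical value of the speed of a Gaussian branching random walk,
\[
  \E M_N\geq\E\max_kY_k=(1+o(1))\,\varsigma J\sqrt{2\log q}.
\]
We have $J\log(2q)\sim(1-s)\log N$ and $J\varsigma^2\sim2(1-s+bs)\log N$. Letting $N\to\infty$ and then $q\to\infty$, we obtain
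\[
  \liminf_{N\to\infty}\frac{\E M_N}{\log N}\geq2\sqrt{(1-s)(1-s+bs)}=\frac b{\sqrt{b-1}}=v(L).
\]
Together with \eqref{eqn:borell} and the first part of the theorem, this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
Zhai's theorem \cite[Theorem 1.1]{Zhai} concerns an arbitrary finite connected graph $(V,E)$. Let $r$ be its largest effective resistance, and let $\mathsf M$ be the expected maximum of the free field whose increments have the effective resistances as variances. The theorem states that the cover time $\mathcal C$ satisfies, for universal constants $c,C$ and all $t\geq C$,
\[
  \P\Big(\big|\mathcal C-|E|\mathsf M^2\big|\geq|E|\big(\mathsf M\sqrt{tr}+tr\big)\Big)\leq Ce^{-ct}.
\]
For $G_N$ we have $|E_N|\sim2|D|N^2$, $\ \mathsf M=\E M_N/\sqrt{2\pi}$, and $r\leq C\log N$ by Lemma~\ref{lem:global}. A domain of slope $L\leq1$ also has slope $1$. So Theorem~\ref{thm:anomalous} and \eqref{eqn:borell} give $\E M_N\sim v\log N$, with $v=2$ in the first case and $v=v(L)$ in the second. Hence $\mathcal C_N/(|D|(N\log N)^2)$ converges in probability to $v^2/\pi$.
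\end{proof}

\end{document}
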